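\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath,enumerate}
\usepackage[british]{babel}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\kn}{K_{n,n}}
\newcommand{\own}{\operatorname{own}}
\newcommand{\Z}{\mathbb{Z}}

\title{Tight bounds for monochromatic cycle partitions\\ of complete and complete bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that for every $n$, every $r$-locally edge-coloured $K_n$ or $\kn$ has a partition into $O(r\log r)$ monochromatic cycles. It is enough that the vertices see $r$ colours on average, which answers a question of Conlon and Stein.\\
We also construct $r$-colourings of $K_n$ that need $\Omega(r\log r)$ monochromatic paths. More precisely, for all $r\geq 2$ and $n\geq 2r$, the worst-case number of paths or cycles is $\Theta(r\log\min\{r,n/r\})$ in each of these settings.
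\end{abstract}

\section{Introduction}

How many disjoint monochromatic cycles does it take to cover the vertices of a complete graph whose edges are coloured with $r$ colours? As is customary, such a colouring is called an \emph{$r$-colouring}, and vertices and edges are admitted as degenerate cycles. For $r=2$, two cycles are enough, by a theorem of Bessy and Thomass\'e~\cite{BT10}. Erd\H os, Gy\'arf\'as and Pyber~\cite{EGP91} proved that $O(r^2\log r)$ cycles are enough for every $r$-coloured $K_n$. Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy and Szemer\'edi~\cite{GRSS06} lowered this to $100r\log r$, provided that $n$ is large in terms of $r$.

The answer was long expected to be linear in $r$. It was conjectured that $r$ paths~\cite{Gya89}, and even $r$ cycles~\cite{EGP91}, always suffice. Pokrovskiy~\cite{Pok14} found colourings that need $r+1$ cycles. Recently Li and Wang~\cite{LW26} showed that $(1-o(1))r\log\log r$ paths may be necessary. This left the order of magnitude between $r\log\log r$ and $r\log r$.

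For $r$-colourings of $\kn$ the gap is wider. Peng, R\"odl and Ruci\'nski~\cite{PRR02}, following Haxell~\cite{Hax97}, gave an upper bound of $O(r^2\log r)$. Lang and Stein~\cite{LS17} obtained $4r^2$ for large $n$, and Li and Wang~\cite{LW26} proved a lower bound of $\Omega(r\log r)$.

\bigskip

The bound of Lang and Stein holds for a larger class of colourings. Say that a vertex \emph{sees} the colours of its incident edges. A colouring is \emph{$r$-local} if each vertex sees at most $r$ colours, and it is \emph{$r$-mean} if the average number of colours seen by a vertex is at most $r$. Thus $r$-colourings are $r$-local, and $r$-local colourings are $r$-mean.

Conlon and Stein~\cite{CS16} partitioned every $r$-locally coloured $K_n$ into $O(r^2\log r)$ monochromatic cycles. The main theorem of~\cite{LS17} states that, for large $n$, one can use $2r^2$ cycles for $r$-local colourings of $K_n$, and $4r^2$ cycles for those of $\kn$. S\'ark\"ozy~\cite{Sar20} improved the first of these bounds to $O(r\log r)$, again for large $n$. Much less is known about $r$-mean colourings of $K_n$. Conlon and Stein~\cite{CS16} asked whether the number of cycles is bounded by any function of $r$, and confirmed this for $r=2$. The case $r=3$ was settled by Bir\'o, Lang, Martin, Mota, Pokrovskiy, Ruszink\'o and S\'ark\"ozy~\cite{BLM26}.

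We determine the order of magnitude in all of these problems. With logarithms to base $2$, put
\[
h(n,r):=r\log\min\{r,n/r\}.
\]
Our first result is the upper bound.

\begin{theorem}\label{thm:upper}
There is a constant $C$ such that for all integers $r\geq 2$ and $n\geq 2r$ the following holds.
\begin{enumerate}[(a)]
\item Every $r$-mean coloured $K_n$ has a partition into at most $C\,h(n,r)$ monochromatic cycles.
\item Every $r$-mean coloured $\kn$ has a partition into at most $C\,h(n,r)$ monochromatic cycles.
\end{enumerate}
\end{theorem}

For $n<2r$ one can use $n$ vertices or $n$ edges, so $O(r\log r)$ cycles suffice for every $n$. Even for $r$-colourings, this improves the bound for $\kn$, and it removes the assumption that $n$ is large from the bound of~\cite{GRSS06} for $K_n$. It also answers the question of Conlon and Stein for all $r$. The proof does not use the regularity lemma.

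\smallskip

Our second result shows that Theorem~\ref{thm:upper} is sharp, already for $r$-colourings and for paths.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that for all integers $r\geq 2$ and $n\geq 2r$, both $K_n$ and $\kn$ have an $r$-colouring in which every partition into monochromatic paths has at least $c\,h(n,r)$ paths.
\end{theorem}

In particular, the bounds of~\cite{GRSS06} and~\cite{Sar20} are optimal up to a constant factor. For $\kn$, the order $r\log r$ in Theorem~\ref{thm:lower} is due to Li and Wang. What is new is the bound for $K_n$, and the dependence on $n$.

Every cycle has a spanning path. So the worst-case number of pieces is $\Theta(h(n,r))$, whether the host graph is $K_n$ or $\kn$, whether the pieces are paths or cycles, and whether we allow $r$-colourings, $r$-local colourings or $r$-mean colourings. In the remaining range $n<2r$ it is $\Theta(n)$, by Fact~\ref{fact:blocks} below. Our constants $c$ and $C$ are far apart, and we leave the leading constant open.

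\medskip

Section~\ref{sec:upper} contains the proof of Theorem~\ref{thm:upper}, and Section~\ref{sec:lower} that of Theorem~\ref{thm:lower}. Either section can be read without the other.

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

We follow the plan of Erd\H os, Gy\'arf\'as and Pyber~\cite{EGP91}: set aside a robustly hamiltonian monochromatic subgraph, cover most other vertices greedily, and absorb what is left. The greedy step, in Subsection~\ref{sec:heavy}, works with weights so that it can deal with vertices that see many colours. The key new tool is Lemma~\ref{lem:twostars} in Subsection~\ref{sec:oneside}, which covers the small side of an unbalanced complete bipartite graph with only $2r$ cycles. Subsection~\ref{sec:absorb} provides an absorber whose size depends polynomially on $r$, and completes the proof.

In this section, a cycle in a bipartite graph is an ordinary cycle or an edge, so it meets the two classes in equally many vertices. By $[A,B]$ we mean an edge-coloured complete bipartite graph with classes $A\neq\emptyset$ and $B$. We write $d(v)$ for the number of colours that $v$ sees in it. For a function $\omega$ and a set $S$ we let $\omega(S):=\sum_{v\in S}\omega(v)$, and we use $d(S)$ in the same way. Finally, $G_c$ is the graph formed by the edges of colour $c$ and their ends.

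\subsection{Heavy cycles}\label{sec:heavy}

The next lemma rests on a weak form of the weighted Erd\H os--Gallai theorem of Bondy and Fan~\cite{BF91}. We include the short argument.

\begin{lemma}\label{lem:heavy}
Let every vertex of $A$ see at most $r$ colours in $[A,B]$, and let $B\neq\emptyset$. Suppose that $\omega\colon B\to\mathbb R$ satisfies $\omega(b)\geq d(b)$ for all $b\in B$, and that $\omega(B)\leq r|A|$. Then there is a monochromatic cycle $Q$ with $\omega(B\cap V(Q))\geq \omega(B)/(4r)$.
\end{lemma}

\begin{proof}
Give each edge $ab$ with $b\in B$ the weight $\omega(b)$. The total weight is $|A|\,\omega(B)$, while
\[
\sum_c|V(G_c)|=d(A)+d(B)\leq 2r|A|.
\]
So some $G_c$ has weight at least $T|V(G_c)|$, where $T:=\omega(B)/(2r)$. Repeatedly deleting vertices of weighted degree less than $T$ from $G_c$, we reach a non-empty subgraph $F$ in which all weighted degrees are at least $T$.

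Start at any vertex of $F$, and keep moving along a heaviest edge to an unvisited vertex, for as long as this is possible. This gives a path $v_1\dots v_\ell$ that contains all neighbours of $v_\ell$. If $v_i$ is such a neighbour, then $v_iv_{i+1}$ is at least as heavy as $v_iv_\ell$, because $v_\ell$ was unvisited when we left $v_i$. Hence, if $v_j$ is the first neighbour of $v_\ell$, the path $v_j\dots v_\ell$ has weight at least $T$. It spans a cycle $Q$ of $F$, and each vertex of $B$ lies in at most two of its edges. Therefore $\omega(B\cap V(Q))\geq T/2$.
\end{proof}

\begin{corollary}\label{cor:greedy}
Let $\kn$ be $r$-locally coloured and let $x\geq 1$. Then at most $\lceil 4r\ln x\rceil$ disjoint monochromatic cycles cover all but at most $n/x$ vertices of each class.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:heavy} repeatedly with $\omega\equiv r$. Each cycle removes at least a $1/(4r)$ fraction of what remains, and leaves a balanced graph.
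\end{proof}

\subsection{Covering one side}\label{sec:oneside}

Conlon and Stein~\cite{CS16} showed that if $[A,B]$ is $r$-locally coloured and $|A|\geq r^{r+3}|B|$, then $r^2$ disjoint monochromatic cycles cover $B$. Related lemmas for $r$-colourings appear in~\cite{EGP91,GRSS06,DP26}. The following lemma gives $2r$ cycles as soon as $|A|\geq 16r^3|B|$, and it allows the vertices of $B$ to see many colours.

As in~\cite{EGP91}, we arrange the vertices of $B$ in cyclic sequences and join consecutive vertices through common neighbours in $A$. The colours will be dictated by just two vertices of $A$.

\begin{lemma}\label{lem:twostars}
Let every vertex of $A$ see at most $r$ colours in $[A,B]$, and suppose that $d(B)\leq |A|/(16r^2)$. Then $B$ can be covered with at most $2r$ disjoint monochromatic cycles.
\end{lemma}

\begin{proof}
For a colour $c$ and $b,b'\in B$, possibly equal, let $\lambda_c(b,b')$ be the number of vertices of $A$ joined to both $b$ and $b'$ in colour $c$. The colours at a vertex $a\in A$ partition $B$ into at most $r$ non-empty sets, which we call the \emph{blocks} of $a$. Each block comes with its colour. If $b$ lies in the block $Y$ of $a$, and $Y$ has colour $c$, put
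\[
s_a(b):=|Y|\qquad\text{and}\qquad f_a(b):=\sum_{b'\in Y}\frac1{\lambda_c(b,b')}.
\]
For every $a\in A$ we have $\sum_{b\in B}1/s_a(b)\leq r$. For every $b\in B$ we have
\[
\sum_{a\in A}f_a(b)=\sum_{b'\in B}\bigl|\{c:\lambda_c(b,b')>0\}\bigr|\leq d(B),
\]
since the term $1/\lambda_c(b,b')$ occurs for exactly $\lambda_c(b,b')$ vertices $a$. Choosing two vertices of $A$ independently and uniformly, we therefore find $a_1,a_2\in A$ with
\begin{equation}\label{eq:stars}
\sum_{b\in B}\left(\frac{f_{a_1}(b)}{s_{a_2}(b)}+\frac{f_{a_2}(b)}{s_{a_1}(b)}\right)\leq\frac{2r\,d(B)}{|A|}\leq\frac1{8r}.
\end{equation}

From now on we only consider the blocks of $a_1$ and those of $a_2$. We regard these as different even if they coincide as sets, and we order all of them by increasing size, breaking ties arbitrarily. A \emph{cell} is the intersection of a block of $a_1$ with a block of $a_2$. It is \emph{owned} by the later of these two blocks. For a block $Y$ of colour $c$, let $\own(Y)$ be the union of the cells it owns, and put
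\[
g(Y):=\frac1{|Y|}\sum_{b\in\own(Y)}\ \sum_{b'\in Y}\frac1{\lambda_c(b,b')}.
\]
If $Y$ is a block of $a_i$ and $b\in\own(Y)$, then $|Y|\geq s_{a_{3-i}}(b)$. So~\eqref{eq:stars} gives
\begin{equation}\label{eq:g}
\sum_Y g(Y)\leq\frac1{8r}.
\end{equation}
The \emph{cost} of a cyclic sequence $b_1,\dots,b_\ell$ of distinct vertices in a block of colour $c$ is $\sum_{j=1}^{\ell}1/\lambda_c(b_j,b_{j+1})$, where $b_{\ell+1}:=b_1$. The empty sequence has cost $0$.

\begin{claim}\label{cla:sequences}
One can choose in each block $Y$ a cyclic sequence of cost at most $8r\,g(Y)$, in such a way that these sequences partition $B$.
\end{claim}

\begin{proof}
We treat the blocks in order. Each block will use at most half of any cell that it does not own, and all vertices that are still unused in the cells that it owns. This ensures that we obtain a partition of $B$.

Suppose it is the turn of $Y$, which has colour $c$, and let $U$ be the set of unused vertices of $\own(Y)$. Every cell lies in only two blocks, so $|U|\geq|\own(Y)|/2$, and the cells of $Y$ not owned by $Y$ are untouched. Let $Z$ be a largest one of the latter cells, or $Z=\emptyset$ if there is none. As $Y$ is the union of at most $r$ cells,
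\[
|Y|\leq 2|U|+r|Z|.
\]
If $U=\emptyset$, we take the empty sequence. So assume that $U\neq\emptyset$.

If $|Z|<2|U|$, then $|Y|\leq 4r|U|$. Arrange $U$ in a uniformly random cyclic order. For any $b,b'\in U$, the probability that $b'$ is the successor of $b$ is at most $2/|U|$, also when $|U|=1$. So the expected cost is at most
\[
\frac{2}{|U|}\sum_{b,b'\in U}\frac1{\lambda_c(b,b')}\leq 8r\,g(Y).
\]

If $|Z|\geq 2|U|$, then $|Y|\leq 2r|Z|$. Take a uniformly random sequence of $|U|$ distinct vertices of $Z$, and alternate it with the vertices of $U$. This uses at most half of $Z$. The predecessor and the successor of each $b\in U$ are both uniformly distributed in $Z$, so the expected cost is
\[
\frac{2}{|Z|}\sum_{b\in U}\sum_{b'\in Z}\frac1{\lambda_c(b,b')}\leq 4r\,g(Y).
\]
In either case, we fix an outcome whose cost is at most the expectation.
\end{proof}

By~\eqref{eq:g}, the sequences of Claim~\ref{cla:sequences} have total cost at most $1$. List all their consecutive pairs $(b_j,b_{j+1})$ in increasing order of $\lambda_c(b_j,b_{j+1})$, where $c$ is the colour of the respective block. The $i$-th value in this list is at least $i$, as otherwise the first $i$ pairs alone would cost more than $1$. So we can greedily assign to the pairs distinct common neighbours in $A$, each in the required colour. This turns every non-empty sequence into a monochromatic cycle, which is an edge if the sequence has only one vertex. The cycles are disjoint and cover $B$, and there are at most $2r$ of them.
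\end{proof}

Combining the last two lemmas, we can cover $B$ under much weaker assumptions.

\begin{corollary}\label{cor:oneside}
Let $r,K\geq 2$, and let every vertex of $A$ see at most $r$ colours in $[A,B]$. Suppose that $2|B|\leq|A|\leq Kr$ and $d(B)\leq r|A|$. Then $B$ can be covered with $O(r\log\min\{r,K\})$ disjoint monochromatic cycles.
\end{corollary}

\begin{proof}
Put $\omega(b):=d(b)+r$, so that $\omega(B)\leq 2r|A|$. We remove monochromatic cycles one at a time, and write $A'$ and $B'$ for the current sets of uncovered vertices. Throughout, $|A'|\geq|A|-|B|\geq|A|/2$, and hence $\omega(B')\leq 4r|A'|$. So Lemma~\ref{lem:heavy} applies to $[A',B']$ with $4r$ in place of $r$, as long as $B'\neq\emptyset$. For any $x\geq1$, after at most $\lceil16r\ln x\rceil$ steps we have $\omega(B')\leq 2r|A|/x$.

Taking $x=64r^3$ gives $d(B')\leq|A'|/(16r^2)$, and Lemma~\ref{lem:twostars} covers $B'$ with $2r$ further cycles. Taking $x=2K$ instead gives $\omega(B')\leq r^2$. Then $|B'|\leq r$, and at most $r$ disjoint edges cover $B'$.
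\end{proof}

\subsection{Absorption}\label{sec:absorb}

We build the absorber from a robustly matchable graph of bounded degree, as in Montgomery's distributive absorption~\cite{Mon19}. This requires two known results. The first is the existence of linear-size superconcentrators.

\begin{theorem}[Pippenger~\cite{Pip77}]\label{thm:super}
There is a constant $\Delta_0$ such that for every $k\geq1$ there is a digraph $D$ with at most $\Delta_0k$ vertices, all in- and out-degrees at most $\Delta_0$, and disjoint sets of $k$ inputs and $k$ outputs, with the following property. For $1\le j\leq k$, any $j$ inputs can be joined to any $j$ outputs, in some order, by $j$ vertex-disjoint directed paths.
\end{theorem}

\begin{theorem}[Fox and Sudakov~\cite{FS09}]\label{thm:fs}
Let $H$ be a bipartite graph with maximum degree at most $\Delta$, where $\Delta\geq1$, and let $0<\varepsilon\leq 1$. Every graph with $N\geq 8\Delta\varepsilon^{-\Delta}|V(H)|$ vertices and at least $\varepsilon\binom N2$ edges contains a copy of $H$.
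\end{theorem}

\begin{lemma}\label{lem:absorber}
There is a constant $C_0$ such that the following holds for all integers $r\geq 2$ and $1\leq k\leq n/r^{C_0}$. Every $r$-locally coloured $\kn$ has a monochromatic subgraph $H$ and sets $X,Y\subseteq V(H)$ of size $k$, lying in opposite classes, such that $H-(X'\cup Y')$ has a Hamilton cycle whenever $X'\subseteq X$, $Y'\subseteq Y$ and $|X'|=|Y'|$.
\end{lemma}

\begin{proof}
We first construct $H$ as an abstract graph. Let $D$ be given by Theorem~\ref{thm:super}. Define a graph $F$ with two adjacent vertices $z^-,z^+$ for every $z\in V(D)$, and an edge $z_1^+z_2^-$ for every arc $z_1z_2$ of $D$. For every input $z$ add a new vertex $x_z$ adjacent to $z^-$, and for every output $z$ add a new vertex $y_z$ adjacent to $z^+$. Let $X$ be the set of the $x_z$, and $Y$ the set of the $y_z$. Then $F$ is bipartite, with classes $F^+=X\cup\{z^+:z\in V(D)\}$ and $F^-=Y\cup\{z^-:z\in V(D)\}$.

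Let $X'\subseteq X$ and $Y'\subseteq Y$ have equal size. Take disjoint paths in $D$ that join the inputs corresponding to $X\setminus X'$ to the outputs corresponding to $Y\setminus Y'$. For each of these paths $z_1\dots z_\ell$, select the edges
\[
x_{z_1}z_1^-,\quad z_1^+z_2^-,\quad\dots,\quad z_{\ell-1}^+z_\ell^-,\quad z_\ell^+y_{z_\ell}.
\]
For each $z$ on none of the paths, select $z^-z^+$. The selected edges form a perfect matching $M$ of $F-(X'\cup Y')$.

Now list the edges of $F$ as $u_1v_1,\dots,u_tv_t$, with $u_i\in F^+$ and $v_i\in F^-$. Obtain $H$ from $F$ by adding a cycle $p_1q_1\dots p_tq_t$ on new vertices, together with the edges $p_iu_i$ and $v_iq_i$ for all $i$. If we replace the edge $p_iq_i$ of this cycle by the path $p_iu_iv_iq_i$ for every $u_iv_i\in M$, we get a Hamilton cycle of $H-(X'\cup Y')$. The graph $H$ is connected and bipartite, with $X$ and $Y$ in opposite classes. For some absolute constant $\Delta$, it has at most $\Delta k$ vertices and maximum degree at most $\Delta$.

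It remains to find a monochromatic copy of $H$. Since $\sum_c|V(G_c)|\leq 2rn$ and $\sum_c|E(G_c)|=n^2$, some $G_c$ has $N>0$ vertices and at least $Nn/(2r)$ edges. As $G_c$ is bipartite, it has at most $N^2/4$ edges, so $N\geq 2n/r$. As $N\leq 2n$, it has at least $\frac1{2r}\binom N2$ edges. If $C_0$ is large enough, then $N\geq 2r^{C_0-1}k\geq 8\Delta^2(2r)^{\Delta}k$, and Theorem~\ref{thm:fs} finds $H$ in $G_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We start with (b). Let $A$ and $B$ be the classes of an $r$-mean coloured $\kn$, so that $d(A)+d(B)\leq 2rn$. Put $s:=6r$. Let $A_0\subseteq A$ and $B_0\subseteq B$ each consist of $\lfloor n/3\rfloor$ vertices that see the most colours in their class. For any other vertex $v$, more than $n/3$ vertices see at least $d(v)$ colours, and thus $d(v)\leq s$. Moreover,
\[
2|B_0|\leq|A\setminus A_0|\leq n\qquad\text{and}\qquad d(B_0)\leq 2rn\leq s|A\setminus A_0|,
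\]
and the same holds with $A$ and $B$ interchanged. So Corollary~\ref{cor:oneside}, with $s$ in place of $r$ and $K=n/r$, applies to the disjoint graphs $[A\setminus A_0,B_0]$ and $[B\setminus B_0,A_0]$. It covers $A_0\cup B_0$ with $O(h(n,r))$ disjoint monochromatic cycles. The uncovered vertices span an $s$-locally coloured $K_{m,m}$, where $m=n-2\lfloor n/3\rfloor$.

By Corollary~\ref{cor:greedy} with $x=n/r$, we can cover all but at most $r$ vertices in each class of this graph with $O(r\log(n/r))$ cycles, and then finish with at most $r$ edges. It therefore suffices to show that $K_{m,m}$ also has a partition into $O(s\log s)$ monochromatic cycles. If $m<s^{C_0}$, this follows from Corollary~\ref{cor:greedy} with $x=2m$.

Otherwise, take $H$, $X\subseteq A$ and $Y\subseteq B$ from Lemma~\ref{lem:absorber}, with $k:=\lfloor m/s^{C_0}\rfloor\geq m/(2s^{C_0})$. Since $H$ is hamiltonian, deleting its vertices leaves a balanced graph. Apply Corollary~\ref{cor:greedy} to that graph, with $x=32s^{C_0+3}$. After $O(s\log s)$ cycles, the uncovered vertices outside $H$ form sets $A'\subseteq A$ and $B'\subseteq B$ with
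\[
|A'|=|B'|\leq\frac{m}{32s^{C_0+3}}\leq\frac{k}{16s^3}.
\]
Hence Lemma~\ref{lem:twostars} applies to $[X,B']$ and to $[Y,A']$, and covers $A'\cup B'$ with at most $4s$ cycles. These use exactly $|B'|$ vertices of $X$ and exactly $|A'|$ vertices of $Y$. So one more monochromatic cycle covers the rest of $H$. This proves (b).

For (a), if $n$ is odd, we take a vertex that sees the most colours as a cycle on its own. Split the other vertices into two halves of size $n':=\lfloor n/2\rfloor$. The edges between the halves form an $r$-mean coloured $K_{n',n'}$. If $n'\geq 2r$ we apply (b), noting that $h(n',r)\leq h(n,r)$. If $n'<2r$ we use a perfect matching, noting that $r\leq h(n,r)$.
\end{proof}

\section{Complete graphs that need many paths}\label{sec:lower}

This section is devoted to Theorem~\ref{thm:lower}, which we derive from the following lemma. We write $[k]$ for $\{1,\dots,k\}$.

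\begin{lemma}\label{lem:construction}
There is a $q_0\geq 2$ such that for all integers $q\geq q_0$, $w\geq1$ and $n\geq q^5w$, the graph $K_n$ has a $5q^4w$-colouring in which any family of at most $\frac18q^4w\log q$ disjoint monochromatic paths misses at least $n/q^2$ vertices.
\end{lemma}

We will also use a simple colouring with small components.

\begin{fact}\label{fact:blocks}
For all $\ell,p\geq1$, there is a $p$-colouring of $K_\ell$ in which every monochromatic component has at most $2\lceil\ell/p\rceil$ vertices.
\end{fact}

\begin{proof}
Label the vertices with elements of $\Z_p$, using each label at most $\lceil\ell/p\rceil$ times. Colour each edge with the sum of the labels of its ends. Then a monochromatic component contains at most two different labels.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
A colouring of $K_{2n}$ restricts to one of $\kn$, and $h(2n,r)\geq h(n,r)$. So it is enough to consider $K_n$. Put $M:=\min\{r,n/r\}$ and $q:=\lfloor(M/5)^{1/4}\rfloor$.

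If $q<q_0$, then $M$ is bounded and $h(n,r)=O(r)$. In this case Fact~\ref{fact:blocks} gives an $r$-colouring that needs at least $n/(2\lceil n/r\rceil)\geq r/3$ paths.

If $q\geq q_0$, let $w:=\lfloor r/(5q^4)\rfloor\geq1$. Then $r/10\leq q^4w\leq r/5$ and $n\geq rM\geq q^5w$. Lemma~\ref{lem:construction} gives an $r$-colouring that needs more than $\frac r{80}\log q=\Omega(r\log M)$ paths.
\end{proof}

The argument shows a little more: for large $r$ and $n\geq r^2$, it may take $\Omega(r\log r)$ paths even to cover all but $n/\sqrt r$ vertices of $K_n$.

The closest relative of our construction is that of Li and Wang~\cite{LW26}. There, the colour of an edge is the value of a random injection attached to one end, evaluated at the class of the other end. The idea of using random injections to separate the components, and of counting the vertices that avoid all chosen components, appears in their work. The new feature here is a second injection, attached to the other end and evaluated at part of the output of the first. Its effect is that the edges between two sets are of little use for covering \emph{either} of the sets.

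\subsection{The colouring}\label{sec:colouring}

In the rest of the paper we prove Lemma~\ref{lem:construction}, assuming that $q$ is sufficiently large. Put
\[
\rho:=q^3w,\qquad m:=\tfrac14\log q,\qquad N:=n/q\geq q\rho.
\]
Split the vertices of $K_n$ into \emph{parts} $V_1,\dots,V_q$ of size $\lfloor N\rfloor$ or $\lceil N\rceil$, so that $N/2\leq|V_a|\leq 2N$. Colour the inside of each part as in Fact~\ref{fact:blocks}, always with the same $q\rho=q^4w$ colours, which we use nowhere else. Then
\begin{equation}\label{eq:inner}
\text{a monochromatic path inside a part has at most $6N/(q\rho)$ vertices.}
\end{equation}

To colour the other edges, we make the following choices for all $1\leq a<b\leq q$, uniformly at random and independently.
\begin{itemize}
\item Each $u\in V_a$ gets a map $f_u^b\colon[q]\to[2q]\times[q^2]\times\Z_w$ whose first coordinate is injective.
\item Each $v\in V_b$ gets a \emph{type} $t_v^a\in[q]$, and a map $g_v^a\colon[q^2]\to[2q^2]\times\Z_w$ whose first coordinate is injective.
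\end{itemize}
For $u\in V_a$ and $v\in V_b$ with $a<b$, compute in turn
\[
t:=t_v^a,\qquad (i,k,x):=f_u^b(t),\qquad (j,y):=g_v^a(k).
\]
We call $(a,b,t,i,k,x,j,y)$ the \emph{signature} of the edge $uv$, and give this edge the colour
\[
(a+b,\ i,\ j,\ x+y)\in\Z_q\times[2q]\times[2q^2]\times\Z_w.
\]
In total, we have used at most $q^4w+4q^4w$ colours.

\begin{claim}\label{cla:signature}
If two edges between parts have a common end and the same colour, then they have the same signature.
\end{claim}

\begin{proof}
We show that one end of an edge and its colour determine the signature. The part of that end and the value of $a+b$ in $\Z_q$ determine the other part, and hence $a$ and $b$. The colour contains $i$ and $j$.

If the given end is $u\in V_a$, then $i$ determines $t$, since the first coordinate of $f_u^b$ is injective. Now $f_u^b(t)$ gives $k$ and $x$, and $x+y$ gives $y$. If the given end is $v\in V_b$, then $t=t_v^a$, and $j$ determines $k$, since the first coordinate of $g_v^a$ is injective. Now $g_v^a(k)$ gives $y$, and $x+y$ gives $x$.
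\end{proof}

\subsection{Tests}\label{sec:tests}

The trace of a monochromatic path on a part is described by a single condition on the random data. To make this precise, we define \emph{tests} on each part $V_a$. The tests are arranged in \emph{groups}, and each group has a \emph{reservoir}.
\begin{itemize}
\item For $b>a$ and $t\in[q]$, there is a group with one test for each $(i,k,x)\in[2q]\times[q^2]\times\Z_w$. A vertex $u\in V_a$ passes this test if $f_u^b(t)=(i,k,x)$. The group has $2\rho$ tests, and its reservoir is the set of all $v\in V_b$ with $t_v^a=t$.
\item For $b<a$, $t\in[q]$ and $k\in[q^2]$, there is a group with one test for each $(j,y)\in[2q^2]\times\Z_w$. A vertex $v\in V_a$ passes this test if $t_v^b=t$ and $g_v^b(k)=(j,y)$. The group has $2\rho/q$ tests, and its reservoir is the set of all $u\in V_b$ for which $f_u^a(t)$ has second coordinate $k$.
\end{itemize}
Let $P$ be a monochromatic path that meets $V_a$ but is not contained in it. By Claim~\ref{cla:signature}, all edges of $P$ have the same signature. This signature specifies a test on $V_a$, which we call \emph{the test of $P$}, and
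\begin{equation}\label{eq:alternate}
\parbox{0.8\textwidth}{$P$ alternates between vertices of $V_a$ that pass its test, and vertices in the reservoir of the group of this test.}
\end{equation}

Call a set of tests on $V_a$ \emph{sparse} if it has at most $m\rho$ elements and contains at most a quarter of each group.

\begin{claim}\label{cla:avoid}
Let $S$ be a sparse set of tests on $V_a$. Then any given vertex of $V_a$ fails all tests in $S$ with probability at least $q^{-1/2}$.
\end{claim}

\begin{proof}
Fix $v\in V_a$, and let $S_b$ be the set of tests in $S$ that belong to the index $b\neq a$. We show that $v$ fails all of $S_b$ with probability at least $4^{-|S_b|/\rho}$. These events are independent for different $b$, and $4^{-|S|/\rho}\geq4^{-m}=q^{-1/2}$, so the claim will follow. We use that $1-z\geq4^{-z}$ for $0\leq z\leq1/2$.

First let $b>a$, and let $s_t\leq\rho/2$ be the number of tests of $S_b$ in the group indexed by $t$. Reveal $f_v^b(1),\dots,f_v^b(q)$ in turn. Given the earlier values, $f_v^b(t)$ is uniform on a set of at least $q\cdot q^2w=\rho$ triples. So the probability in question is at least $\prod_t(1-s_t/\rho)\geq4^{-|S_b|/\rho}$.

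Now let $b<a$, and let $s_{t,k}\leq\rho/(2q)$ be the number of tests of $S_b$ in the group indexed by $t$ and $k$. Condition on $t_v^b=t$, and reveal the values of $g_v^b$ in turn. Given the earlier values, $g_v^b(k)$ is uniform on a set of at least $q^2w=\rho/q$ pairs. So by the inequality of arithmetic and geometric means, the probability in question is at least
\[
\frac1q\sum_{t\in[q]}\ \prod_{k\in[q^2]}\left(1-\frac{q\,s_{t,k}}\rho\right)\geq\frac1q\sum_{t\in[q]}4^{-q\sum_ks_{t,k}/\rho}\geq4^{-|S_b|/\rho}.\qedhere
\]
\end{proof}

\begin{claim}\label{cla:random}
With positive probability, both of the following hold.
\begin{enumerate}[(i)]
\item The reservoir of each group $\Gamma$ has at most $2|\Gamma|N/(q\rho)$ vertices.
\item For each $a$ and each sparse set $S$ of tests on $V_a$, at least $N/(4\sqrt q)$ vertices of $V_a$ fail all tests in $S$.
\end{enumerate}
\end{claim}

\begin{proof}
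We use the Chernoff bounds for a binomial random variable $\xi$, namely
\[
\Pr(\xi\geq2\mu)\leq e^{-\mu/3}\ \text{ if }\mu\geq\mathbb E\xi,\qquad \Pr(\xi\leq\mu/2)\leq e^{-\mu/8}\ \text{ if }0\leq\mu\leq\mathbb E\xi.
\]

The size of a reservoir is binomial, with mean at most $2N/q$ for the first kind of group, and at most $2N/q^2$ for the second. In both cases this bound equals $|\Gamma|N/(q\rho)$, which is at least $2q^2$. There are at most $q^5$ groups altogether. So (i) fails with probability at most $q^5e^{-2q^2/3}$.

For fixed $a$ and $S$, the number of vertices counted in (ii) is binomial, and by Claim~\ref{cla:avoid} its mean is at least $N/(2\sqrt q)$. So it is less than $N/(4\sqrt q)$ with probability at most $e^{-N/(16\sqrt q)}\leq e^{-\rho\sqrt q/16}$. There are at most $2q^3\rho$ tests on $V_a$, and hence at most $(2eq^3/m)^{m\rho}\leq q^{3m\rho}$ sparse sets. So (ii) fails with probability at most
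\[
q\exp\bigl(-\rho(\sqrt q/16-3m\ln q)\bigr).
\]
Both failure probabilities tend to $0$ as $q\to\infty$, uniformly in $w$ and $n$.
\end{proof}

\subsection{Finding uncovered vertices}

Fix a colouring as in Claim~\ref{cla:random}, and consider a family of at most $\frac18q^4w\log q=mq\rho/2$ disjoint monochromatic paths. Each path meets at most two parts, so some part $V_a$ meets at most $m\rho$ of the paths. We discard all other paths.

By~\eqref{eq:inner}, the paths contained in $V_a$ cover at most $6mN/q$ vertices. Each of the other paths has a test on $V_a$. Let $S_0$ be the set of these tests, so that $|S_0|\leq m\rho$. Call a group \emph{crowded} if more than a quarter of its tests lie in $S_0$.

The crowded groups contain at most $4m\rho$ tests in total. By Claim~\ref{cla:random}(i), their reservoirs contain at most $8mN/q$ vertices in total. By~\eqref{eq:alternate}, a path has at most one more vertex in $V_a$ than in its reservoir. Since the paths are disjoint, those whose test lies in a crowded group cover at most
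\[
8mN/q+m\rho\leq9mN/q
\]
vertices of $V_a$.

The tests of $S_0$ outside the crowded groups form a sparse set $S$. By Claim~\ref{cla:random}(ii), at least $N/(4\sqrt q)$ vertices of $V_a$ fail all tests in $S$. By~\eqref{eq:alternate}, none of these vertices lies on a path whose test is in $S$. So the number of uncovered vertices of $V_a$ is at least
\[
\frac N{4\sqrt q}-\frac{15mN}q\geq\frac Nq=\frac n{q^2},
\]
where we use that $m=\frac14\log q$ and that $q$ is large. This proves Lemma~\ref{lem:construction}, and with it Theorem~\ref{thm:lower}.

\begin{thebibliography}{99}

\bibitem{BT10} S.~Bessy and S.~Thomass\'e, \emph{Partitioning a graph into a cycle and an anticycle, a proof of Lehel's conjecture}, J. Combin. Theory Ser. B \textbf{100} (2010), 176--180.

\bibitem{BLM26} C.~Bir\'o, R.~Lang, R.~R. Martin, G.~O. Mota, A.~Pokrovskiy, M.~Ruszink\'o and G.~N. S\'ark\"ozy, \emph{Monochromatic cycle partitions in $3$-mean edge-colourings}, arXiv:2607.29336 (2026).

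\bibitem{BF91} J.~A. Bondy and G.~Fan, \emph{Cycles in weighted graphs}, Combinatorica \textbf{11} (1991), 191--205.

\bibitem{CS16} D.~Conlon and M.~Stein, \emph{Monochromatic cycle partitions in local edge colorings}, J. Graph Theory \textbf{81} (2016), 134--145.

\bibitem{DP26} F.~Di Braccio and V.~Patel, \emph{Monochromatic cycle partitions of $r$-edge-coloured graphs with high minimum degree}, arXiv:2601.22117 (2026).

\bibitem{EGP91} P.~Erd\H os, A.~Gy\'arf\'as and L.~Pyber, \emph{Vertex coverings by monochromatic cycles and trees}, J. Combin. Theory Ser. B \textbf{51} (1991), 90--95.

\bibitem{FS09} J.~Fox and B.~Sudakov, \emph{Density theorems for bipartite graphs and related Ramsey-type results}, Combinatorica \textbf{29} (2009), 153--196.

\bibitem{Gya89} A.~Gy\'arf\'as, \emph{Covering complete graphs by monochromatic paths}, Irregularities of Partitions, Springer, 1989, 89--91.

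\bibitem{GRSS06} A.~Gy\'arf\'as, M.~Ruszink\'o, G.~N. S\'ark\"ozy and E.~Szemer\'edi, \emph{An improved bound for the monochromatic cycle partition number}, J. Combin. Theory Ser. B \textbf{96} (2006), 855--873.

\bibitem{Hax97} P.~E. Haxell, \emph{Partitioning complete bipartite graphs by monochromatic cycles}, J. Combin. Theory Ser. B \textbf{69} (1997), 210--218.

\bibitem{LS17} R.~Lang and M.~Stein, \emph{Local colourings and monochromatic partitions in complete bipartite graphs}, European J. Combin. \textbf{60} (2017), 42--54.

\bibitem{LW26} H.~Li and L.~Wang, \emph{Superlinear lower bounds for monochromatic path partitions}, arXiv:2608.09895 (2026).

\bibitem{Mon19} R.~Montgomery, \emph{Spanning trees in random graphs}, Adv. Math. \textbf{356} (2019), 106793.

\bibitem{PRR02} Y.~Peng, V.~R\"odl and A.~Ruci\'nski, \emph{Holes in graphs}, Electron. J. Combin. \textbf{9} (2002), R1.

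\bibitem{Pip77} N.~Pippenger, \emph{Superconcentrators}, SIAM J. Comput. \textbf{6} (1977), 298--304.

\bibitem{Pok14} A.~Pokrovskiy, \emph{Partitioning edge-coloured complete graphs into monochromatic cycles and paths}, J. Combin. Theory Ser. B \textbf{106} (2014), 70--97.

\bibitem{Sar20} G.~N. S\'ark\"ozy, \emph{Monochromatic partitions in local edge colorings}, Acta Math. Hungar. \textbf{161} (2020), 412--421.

\end{thebibliography}

\end{document}
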